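\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Oo}{\mathcal{O}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\Def}{\mathrm{Def}}
\newcommand{\Ext}{\mathrm{Ext}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title{Universality of the smoothing problem for stable surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 14D15, 14J10; Secondary 14J17, 14N20}
\keywords{Stable surface, nonnormal surface, smoothing, local-to-global obstruction}

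\begin{abstract}
Let $\cX\to S$ be a flat projective family over $\overline{\QQ}$ whose fiber $X$ over $0\in S$ is a semi-log-canonical surface. We prove that, \'etale locally on $S$, it is dominated by a family $\cY\to S$ which is exactly the universal deformation of a stable surface with the same singularities as $X$. As a consequence, every germ $S$ with a closed subgerm $Z$, both algebraic over $\overline{\QQ}$, is the deformation space of a stable surface together with its nonnormal locus. The surface can be taken to consist of two smooth components meeting transversally, with $T^1$ ample. In particular, the smoothable members of an equisingular family of stable surfaces can form an arbitrary algebraic germ.
\end{abstract}

\maketitle

\section{Introduction}

This paper determines how badly the local smoothings of a stable surface can fail to extend to global ones. We show that every conceivable behavior occurs, already for the simplest nonnormal surfaces.

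Stable surfaces compactify the moduli space of surfaces of general type \cite{KSB,Ko23}. Unlike stable curves they need not be smoothable, so to understand the boundary one has to know which of them are. The usual approach compares the deformations of a surface $Y$ with those of its singularities. Friedman \cite{Fr83} did this for normal crossings. Tziolas \cite{Tz09} computed the sheaf $T^1_{qG}(Y)$ of local $\QQ$-Gorenstein deformations for a large class of nonnormal singularities, and deduced numerical criteria for smoothability when $H^2(T_Y)=0$. The method has been developed and applied in \cite{Tz10,Ha12,FFP}, among other places.

For a projective surface with ample canonical class, $H^2(T_Y)$ is often nonzero. Persson and Pinkham \cite{PP83} showed that a normal crossing surface with trivial $T^1$ can fail to be smoothable. It is natural to ask whether some general law still governs the passage from local to global, or the way in which the nonnormal surfaces sit in the moduli space.

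Theorem~\ref{main} shows that there is none. Take any projective family $\cX\to S$ over $\overline{\QQ}$ with semi-log-canonical (\emph{slc}) central fiber $X$. The base may be singular or nonreduced, and the family need not be versal or equisingular. The theorem produces a stable surface $Y$ with the same singularities as $X$ whose deformation space is exactly the germ of $S$. Over this germ, the singularities of $Y$ deform as $\cX$ prescribes.

Theorem~\ref{pairs} applies this to surfaces with two smooth components that meet transversally along a smooth curve. Every pair of germs $Z\subset S$ over $\overline{\QQ}$ is the deformation space of such a stable surface together with its nonnormal locus. The sheaf $T^1$ is ample and globally generated in all these examples, so the numerical condition of \cite{Tz09} holds. By Corollary~\ref{locus}, the smoothable members of an equisingular family can form any algebraic germ. Corollary~\ref{divisors} shows that every one-parameter $\QQ$-Gorenstein smoothing is dominated by the generic degeneration along a boundary divisor. These results are local on the base, and the surfaces constructed have very large $K^2$.

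The closest earlier result is Vakil's Murphy's law \cite{Va06}: up to a smooth factor, every singularity of finite type over $\ZZ$ is the deformation space of a smooth surface. We follow his idea of encoding equations in a line arrangement \cite{Mn88,La03,LV13} and taking an abelian cover \cite{Pa91,FP97}. Covers with no deformations beyond those of the arrangement were obtained for particular arrangements in \cite{BC18,BBP}.

Two new difficulties arise here. First, an arrangement deforms equisingularly, while we have to control smoothing parameters. We do so by pulling back arrangements under two projections $X\to\PP^2$ and tying them together at finitely many smooth points. Second, the general choices in Mn\"ev's theorem and in the branch divisor create extra moduli. Proposition~\ref{arrangement} and Lemma~\ref{labels} remove them. Applied to a constant family of smooth surfaces, this also removes the smooth factor from Vakil's theorem on surfaces in characteristic zero, as asked in \cite[\S2]{Va06}.

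\section{Preliminaries}

Put $k=\overline{\QQ}\subset\CC$. Schemes are of finite type over $k$ and points are closed. For deformations and analytic statements we extend scalars to $\CC$. The letter $A$ denotes a local Artin $\CC$-algebra with residue field $\CC$. If $(S,0)$ is a pointed scheme, $S(A)$ is the set of $k$-morphisms $\operatorname{Spec}A\to S$ with image $0$. A bar denotes reduction modulo the maximal ideal of a local ring.

\begin{definition}
A \emph{surface} is a connected, reduced, projective, Cohen--Macaulay scheme of pure dimension two which, outside a finite set, has only smooth points and normal crossing points $(xy=0)\subset\CC^3$. It is \emph{stable} if it is slc and its canonical class is ample.
\end{definition}

\begin{definition}
Let $\Def(Y)(A)$ be the set of isomorphism classes of flat deformations of a surface $Y$ over $A$. A flat family $\cY\to S$ with fiber $Y$ over $0$ is the \emph{universal deformation} of $Y$ if $S(A)\to\Def(Y)(A)$ is bijective for every $A$.
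\end{definition}

Let $\cX\to S$ be a deformation of a surface. At a normal crossing point, let $z$ be a function on $\cX$ that restricts to a local parameter on the double curve. By the Morse lemma with parameters, $\cX$ has the analytic form
\begin{equation}\label{nc}
xy=u(z,s),\qquad u(z,0)=0 .
\end{equation}
Over $A$, such a deformation is trivial if and only if $u=0$. Indeed, its relative singular scheme has ring $A\{z\}/(u,u_z)$, which is flat over $A$ only when $u=0$.

The next lemma is a standard fact about abelian covers; compare \cite{FP97}.

\begin{lemma}\label{equivariant}
Let a finite abelian group $G$ act on a surface $Y$ with quotient $V$, and fix finitely many Cartier divisors on $V$. Assume that near each of its points $Y$ is given over $V$ by equations $w_i^p=z_i$, where the $z_i$ define those divisors that pass through the image point, and that the stabilizer is the group of all multiplications of the $w_i$ by $p$-th roots of unity. Assume also that $G$ acts trivially on $\Ext^1(\Omega_Y,\Oo_Y)$.

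Then the action extends to every deformation $Y_A$, uniquely up to conjugation by an automorphism of the deformation. The quotient $V_A$ is a deformation of $V$ with natural liftings of the divisors, and these data determine $Y_A$.
\end{lemma}

\begin{proof}
The group acts on a hull of $\Def(Y)$ and on the family over it \cite{Ri80}. It acts trivially on the tangent space, hence on the hull, and so it acts on every $Y_A$. The automorphism group of the deformation $Y_A$ is unipotent, so two such actions of the finite group $G$ are conjugate.

The quotient $V_A$ is flat because taking invariants is exact. Lift the $w_i$ to eigenfunctions of the stabilizer. By flatness, the monomials in the $w_i$ with exponents less than $p$ are a local basis of $\Oo_{Y_A}$ over $\Oo_{V_A}$. Thus each $w_i$ is unique up to a unit of $\Oo_{V_A}$, and the functions $w_i^p$ define the lifted divisors.

Two covers with the same lifted divisors are locally isomorphic, since a unit congruent to $1$ has a $p$-th root congruent to $1$. A local isomorphism over $V_A$ that lifts the identity is unique, because it is unique on the \'etale locus. Hence the local isomorphisms glue.
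\end{proof}

\begin{definition}
An \emph{arrangement} $\cA$ is a finite set of lines in $\PP^2$. A \emph{multiple point} is a point on at least three of them. A \emph{deformation} of $\cA$ over a local ring is a lifting of its lines such that the lines through each multiple point still have a common point. We write $\Def(\cA)(A)$ for the set of deformations over $A$, modulo the automorphisms of $\PP^2_A$ that lift the identity.
\end{definition}

Equations will be encoded by von Staudt's complete quadrangles.

\begin{lemma}\label{quadrangle}
Let $(\mu_i,\mu_i')$, $i=1,2,3$, be pairs of elements of a local ring, such that elements of different pairs have different reductions. Let $\ell_i$ be lines $y=\mu_ix+c_i$ whose reductions are not concurrent. Let $\ell_i'$ be the line of slope $\mu_i'$ through the vertex opposite to $\ell_i$. Then $\ell_1',\ell_2',\ell_3'$ have a common point if and only if
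\begin{equation}\label{ceva}
(\mu_1'-\mu_3)(\mu_2'-\mu_1)(\mu_3'-\mu_2)=(\mu_1'-\mu_2)(\mu_2'-\mu_3)(\mu_3'-\mu_1).
\end{equation}
In that case the reductions of the six lines have exactly four multiple points, all in the affine plane.
\end{lemma}

\begin{proof}
The functions $f_i=y-\mu_ix-c_i$ are a basis of the affine linear functions. With indices modulo $3$, the line $\ell_i'$ has equation
\begin{equation}\label{cevian}
(\mu_i'-\mu_{i+2})f_{i+1}-(\mu_i'-\mu_{i+1})f_{i+2}=0,
\end{equation}
and \eqref{ceva} is the vanishing of the determinant. The common point is affine because the $\bar\mu_i'$ are distinct. It is on no $\bar\ell_i$, since $\bar\ell_{i+1}'$ and $\bar\ell_{i+2}'$ meet $\bar\ell_i$ in different vertices. So the six lines are the joins of four points in general position.
\end{proof}

Condition \eqref{ceva} keeps its form in any projective coordinate $\lambda$ on the line at infinity. If the third pair is $(\infty,\infty)$ in this coordinate, it reads $\lambda_1+\lambda_1'=\lambda_2+\lambda_2'$. If the third pair is $(0,\infty)$, it reads $\lambda_1\lambda_1'=\lambda_2\lambda_2'$.

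\section{Local versus Global}

Our main result says that every family of surfaces can be made universal without changing the singularities of its central fiber.

\begin{theorem}\label{main}
Let $\cX\to S$ be a flat projective morphism over $k$ whose fiber $X$ over $0\in S$ is a surface. After replacing $S$ by an \'etale neighborhood of $0$, there are a flat projective morphism $\cY\to S$, whose fiber $Y$ over $0$ is a surface, and a surjective generically finite $S$-morphism $h\colon\cY\to\cX$ with the following properties.
\begin{enumerate}
\item $\cY\to S$ is the universal deformation of $Y$.
\item $Y$ is smooth over the smooth points of $X$. Over the singular points of $X$ the map $h$ is \'etale, except over finitely many normal crossing points, where it is obtained from \eqref{nc} by a substitution $z=w^p$. It induces bijections on the irreducible components of the surfaces and of their double curves.
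\item If $K_X$ is $\QQ$-Cartier, then $K_Y$ is ample. In particular, $Y$ is stable if $X$ is slc.
\item Over each irreducible component of $S$, the general fiber of $\cY$ is smooth if and only if the general fiber of $\cX$ is smooth.
\end{enumerate}
\end{theorem}

Section~4 contains the proof.

\smallskip
\noindent\textbf{Remark.} If $\cX\to S$ is $\QQ$-Gorenstein, then so is $\cY\to S$, by (2). When $X$ is slc, (1) then says that the map from $S$ to the moduli stack of stable surfaces is \'etale at $0$. This stack is defined over $\QQ$, which is the reason for working over $k$.

\smallskip
We now apply the theorem to nonnormal surfaces.

\begin{theorem}\label{pairs}
Let $S$ be a scheme over $k$, let $Z\subset S$ be a closed subscheme, and let $0\in Z$. There is a stable surface $Y$, consisting of two smooth components that meet transversally along a smooth connected curve, such that $T^1(Y)$ is an ample and globally generated line bundle on this curve and the following hold. After replacing $S$ by an \'etale neighborhood of $0$, there is a universal deformation $\cY\to S$ of $Y$ for which
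\begin{enumerate}
\item the deformation given by $s\in S(A)$ is locally trivial if and only if $s\in Z(A)$;
\item the fibers over $Z$ are nonnormal, and all other fibers have at worst Du Val singularities of type $A$;
\item the general fiber over every irreducible component of $S$ not contained in $Z$ is smooth.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $f_1,\dots,f_n$ generate the ideal of $Z$ near $0$. Let $X=(F=0)\subset\PP^3$ be the union of two smooth surfaces of large degree $d$, meeting transversally along a smooth curve $C$. Let $G_1,\dots,G_n$ be general forms of degree $2d$, so that their restrictions to $C$ are linearly independent. Define $\cX\subset\PP^3\times S$ by
\[
F+f_1G_1+\dots+f_nG_n=0 .
\]
Near a point of $C$, the surface $F+\sum a_iG_i=0$ has the form $xy=u$ with
\begin{equation}\label{leading}
u=-\sum a_i\,G_i|_C+O(|a|^2).
\end{equation}

We first check (1)--(3) for $\cX$. Let $s\in S(A)$, and let $I\subset A$ be generated by the $f_i(s)$. If $I=0$ the deformation is trivial. If it is locally trivial, then $u=0$, and \eqref{leading} gives $I=I^2$, so $I=0$. This is (1).

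For small $a\ne0$ the function $u$ is not identically zero, by \eqref{leading}. This gives (2) in an analytic neighborhood of $0$, and hence in a Zariski neighborhood by constructibility.

For each branch of $S$ at $0$ not contained in $Z$, choose an arc in it along which $(f_i)=t^e(a+O(t))$ with $a\neq0$. These finitely many arcs can be chosen before the $G_i$. Then $\sum a_iG_i$ has simple zeros on $C$, so the fibers over the arc are smooth for small $t\ne0$. This is (3).

Now apply Theorem~\ref{main}. The substitution $z=w^p$ does not change whether $u$ vanishes, so $\cY$ satisfies (1) and (2). It satisfies (3) by Theorem~\ref{main}(4). Finally, $T^1(Y)$ is the tensor product of the two normal bundles of the double curve. It is therefore the pullback of $T^1(X)=\Oo_C(2d)$ under a finite map.
\end{proof}

\begin{corollary}\label{locus}
Let $W\subset\mathbb{A}^n$ be a closed subset containing $0$. Over an \'etale neighborhood of $0\in\mathbb{A}^n$ there is a family of stable surfaces as in Theorem~\ref{pairs}, universal for locally trivial deformations, whose smoothable members are exactly those over $W$.
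\end{corollary}

\begin{proof}
Take $S=(\mathbb{A}^n\times0)\cup(W\times\mathbb{A}^1)$ and $Z=\mathbb{A}^n\times0$. The map from $S$ to the moduli stack is \'etale at $0$, and hence near $0$. So the fiber over $s\in Z$ is smoothable if and only if $s$ lies on a component of $S$ not contained in $Z$.
\end{proof}

Thus no invariant that is constant in equisingular families can decide whether a stable surface is smoothable. The next corollary is Theorem~\ref{main} with $S$ a point or a smooth curve. Its second part may be compared with the boundary divisors described in \cite[\S\S4, 11]{Ha12}.

\begin{corollary}\label{divisors}
Let $X$ be an slc surface over $k$.
\begin{enumerate}
\item $X$ is dominated by a stable surface that has the same types of singularities and no nontrivial first order deformations.
\item Every projective $\QQ$-Gorenstein smoothing of $X$ over a smooth $k$-curve is \'etale locally dominated by a smoothing of a stable surface $Y$ with the same types of singularities, such that the moduli stack is a smooth curve at $[Y]$.
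\end{enumerate}
\end{corollary}

\begin{example}
In Theorem~\ref{pairs} take $S=\operatorname{Spec}k[t]/(t^{n+1})$, with $n\ge1$, and $Z=\{0\}$. Then $Y$ has a first order deformation which is nonzero in $H^0(T^1(Y))$ and which extends to order $n$ but not to order $n+1$. If instead $S=\mathbb{A}^n$ and $Z=\{0\}$, the moduli stack is smooth of dimension $n$ at $[Y]$, and $[Y]$ is an isolated point of the boundary.
\end{example}

\begin{example}
Let $(F=0)\subset\PP^3$ have a single singular point $P$, and let $G_1,\dots,G_\tau$ be forms of the same degree as $F$ that give a basis of the Tjurina algebra of $P$. Restrict the family $F+\sum a_iG_i=0$ to any closed subscheme $S\subset\mathbb{A}^\tau$ through $0$. Every singular point of the resulting surface $Y$ is isomorphic to $P$. For each of them, the map from global to local deformations is a closed embedding with image $S$.
\end{example}

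The proof of Theorem~\ref{main} rests on the following form of Mn\"ev's theorem. It has no free parameters, and the arrangement is in general position with respect to a given curve.

\begin{proposition}\label{arrangement}
Let $(S,0)$ be a pointed scheme, $R=\Oo_{S,0}$, and $n\ge1$. Let $B\subset\PP^2$ be a reduced curve and $\Sigma\subset\PP^2$ a finite set. Let $q_1,\dots,q_m\in\PP^2(R)$ have distinct reductions outside $\Sigma$. Then there are affine coordinates $x,y$ on $\PP^2$, an arrangement $\cA$, and a deformation of $\cA$ over $R$, such that:
\begin{enumerate}
\item The induced map $S(A)\to\Def(\cA)(A)$ is bijective for all $A$.
\item Exactly two lines pass through $\bar q_j$. Their lifts meet in $q_j$, and neither lies in the tangent cone of $B$ at $\bar q_j$.
\item The lines avoid $\Sigma$. Away from the $\bar q_j$, they meet $B$ transversally at smooth points, and no two of them meet on $B$.
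\item $\cA$ contains the line at infinity $\ell_\infty$ and the lines $x=1$, $x=2$, $y=1$, $y=2$. It can be ordered, beginning with $\ell_\infty$, $x=1$, $y=1$, so that every later line passes through the intersection of two earlier ones.
\item $\cA$ contains the \emph{diagonals} $y=x$ and $y=2x$, and a sequence of $2n$ further lines, the \emph{tail}, which are alternately horizontal and vertical. None of these lines contains any $\bar q_j$. Consecutive lines of the tail meet on a diagonal. Every affine multiple point on a line of the tail lies on exactly three lines: a horizontal, a vertical and a diagonal.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: the grid.} Call $x=2^i$ and $y=2^i$, for $i\ge0$, the \emph{grid lines}. Let $\mathcal L$ consist of the grid lines and
\[
\ell_\infty,\quad x=0,\quad y=x,\quad y=2x,\quad y=x+1,\quad y=3x-2 .
\]
Keep only the grid lines with $i$ at most some bound $\geq2$. We claim that every deformation of this arrangement becomes constant after a unique change of coordinates.

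Normalize the four multiple points $(0,0)$, $(1,1)$ and the horizontal and vertical points at infinity. This fixes $\ell_\infty$, $x=0$, $x=1$, $y=1$ and $y=x$. Then $y=x+1$ is fixed, since it contains $(0,1)$ and is parallel to $y=x$. This fixes $(1,2)$, and so $y=2x$. The two diagonals now fix the grid lines one after another. The last line joins $(1,1)$ to $(2,4)$. This proves the claim.

Next we choose the coordinates. Take general points $O_1,O_2\in\PP^2$, and call the $2m$ lines $O_iq_j$ the \emph{input lines}. Their reductions, together with the line $O_1O_2$, satisfy (2) and (3) and have no multiple points other than $O_1,O_2$. Let $B_1$ be the union of $B$ and the reduced input lines. We want coordinates with $O_1=(0,0)$ and $O_2=(0,1)$ such that
\begin{itemize}
\item[$(*)$] $B_1$ contains no $\QQ$-rational point of $\PP^2$ except $O_1,O_2$; and every $\QQ$-rational line except $x=0$ avoids $\Sigma$ and, away from $O_1,O_2$, meets $B_1$ transversally at smooth points.
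\end{itemize}

These coordinate systems are parametrized by the stabilizer of $O_1,O_2$ in $\mathrm{PGL}_3$, an open subset of $\mathbb{A}^4$. The orbit of a point other than $O_1,O_2$ is dense in $\PP^2$ or in $O_1O_2$. The orbit of a line other than $O_1O_2$ is dense in the dual plane or in the pencil through one $O_i$. So each rational point or line violates $(*)$ only on a proper closed subset of $\mathbb{A}^4$. Each of these subsets lies in a hypersurface whose degree is bounded, and which is defined over a number field, both independently of the point or line. A point of $k^4$ whose coordinates generate successive extensions of large enough degree lies on none of these hypersurfaces.

Fix coordinates satisfying $(*)$. Then $\mathcal L$ and the input lines together satisfy (2) and (3), and their multiple points are those of $\mathcal L$. The slopes of the reduced input lines and of the branches of $B$ at infinity are distinct and not in $\QQ\cup\{\infty\}$.

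\smallskip
\emph{Step 2: the equations.} Use the coordinate $\lambda$ on $\ell_\infty$ that corresponds to the slope $\mu=(3\lambda+1)/(\lambda+1)$. The values $\lambda=0,1,\infty$ are then the directions of lines of $\mathcal L$. Let $z_1,\dots,z_{2m}\in R$ be the directions of the input lines.

Extend them to $z_1,\dots,z_d\in R$ so that $R$ is the local ring at $\bar z$ of a subscheme of $\mathbb{A}^d_k$ defined by polynomials with integer coefficients and of degree at most one in each variable. This is possible: algebraic coefficients can be adjoined as simple roots of their minimal polynomials, and powers can be avoided by duplicating variables.

Let $K$ be a number field containing the $\bar z_a$ and the $\lambda$-coordinates of $B\cap\ell_\infty$. We use square roots of distinct primes, chosen so that their squarefree products are linearly independent over $K$. Call $d$ of them $t_1,\dots,t_d$. Choose distinct primes $e_1,\dots,e_d$ and put $w_a=z_a+e_at_a$. A \emph{monomial} will mean a product that contains, for each $a$, at most one of the factors $t_a,w_a$.

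Substitute $z_a=w_a-e_at_a$ in the equations of $R$. After adding $1$ to both sides, each takes the form $P=Q$, where $P$ and $Q$ are nonempty sums of monomials, with repetitions allowed. For $a\le2m$ add the equation $z_a+t_a+\dots+t_a=w_a$. Give each side of each equation its own new square root $r$. The \emph{partial sums} of that side are the elements $r+(\text{its first $i$ terms})$, $i\ge0$.

Let $V\subset\PP^1(R)$ consist of $\infty$, the integers from $0$ to the largest prime whose root was used, the elements $z_1,\dots,z_{2m}$, the monomials other than $1$, and the partial sums.

These elements have distinct reductions, none of which lies on $B$. To see this, expand the reduction of a monomial in the $t_a$. Its top term is a positive integer times a product of the $t_a$, and this term determines the monomial. It follows also that a nonempty sum of consecutive terms of a side has nonzero reduction, so the partial sums of one side have distinct reductions. Those of different sides are separated by their roots $r$. The monomials other than $1$ and the partial sums have reductions outside $K$. The remaining elements are covered by Step~1.

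The elements of $V$ satisfy the following relations:
\begin{align*}
(j-1)+(j+1)&=j+j &&\text{for consecutive integers},\\
t\cdot t&=1\cdot t^2 &&\text{for each square root $t$ used},\\
u\cdot v&=1\cdot(uv) &&\text{for each proper factorization of a monomial},\\
b+u&=0+(b+u) &&\text{for consecutive partial sums $b$, $b+u$},\\
(r+P)+r'&=(r'+Q)+r &&\text{for each equation $P=Q$}.
\end{align*}
Each is an instance of \eqref{ceva} in which elements of different pairs have different reductions.

Consider liftings of the reduction of $V$ to $\PP^1(A)$ that fix $0,1,\infty$ and satisfy these relations. In such a lifting the integers and the square roots are constant. The monomials and partial sums are determined by the values of the $w_a$ and of $z_1,\dots,z_{2m}$. The last relations say that these values satisfy our equations. So these liftings are in natural bijection with $S(A)$.

\smallskip
\emph{Step 3: the quadrangles.} We add one quadrangle over $R$ for each relation, one at a time. Let $B'$ be the union of $B$ and the reductions of all lines chosen so far, other than $\ell_\infty$ and the grid lines. Let $(\mu_i,\mu_i')$ be the slopes in the next relation. Their reductions are either rational numbers in $[1,3]$ or lie in $k\setminus\QQ$.

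For a large integer $\nu$ put $\tau_j=2^{\nu^j}$, $1\le j\le6$. Let $\ell_i$ be the line of slope $\mu_i$ through the grid crossing $(\tau_{2i-1},\tau_{2i})$. A fixed nonzero polynomial does not vanish at $\tau$ for large $\nu$. In particular the $\bar\ell_i$ form a triangle, and we define the $\ell_i'$ as in Lemma~\ref{quadrangle}.

\textit{Claim:} For large $\nu$, the reductions of the six new lines have the following properties in the affine plane.
\begin{itemize}
\item[(a)] They avoid $\Sigma$ and meet $B'$ transversally at smooth points.
\item[(b)] Their intersections with $B'$ lie on no grid line.
\item[(c)] They contain no grid crossing, except the one chosen on each $\ell_i$.
\item[(d)] No two of them meet on $B'$ or on a grid line.
\end{itemize}

We work with reductions and drop the bars. The intercept of $\ell_i$ is $c_i=\tau_{2i}-\mu_i\tau_{2i-1}$. By \eqref{cevian}, the intercept of $\ell_i'$ is a linear form in $\tau$ with four nonzero coefficients. All intercepts tend to infinity and no slope lies on $B$, so (a) holds.

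For the rest we use the following observation. Suppose that $\sum\kappa_i2^{b_i(\nu)}$, with fixed $\kappa_i\neq0$ and integers $b_i(\nu)\ge0$, is bounded for infinitely many $\nu$. Pass to a subsequence on which each $b_i$ and each difference $b_i-b_j$ is constant or tends to $\pm\infty$. Group the unbounded terms according to constant differences. Starting from the largest group, we see that each group sums to zero. The $\tau_j$ belong to different groups. Hence a linear form in $\tau$ with $r$ nonzero coefficients cannot stay within bounded distance of a fixed linear combination of fewer than $r$ varying powers of $2$.

Apart from $x=0$, the branches of $B'$ at infinity have the form $y=\mu x+O(1)$ with $\mu\neq0$. A new line does not meet the parallel ones in the affine plane, since these are lines. So at an intersection of $B'$ with a new line of intercept $c$, each coordinate is $0$ or $\kappa c+O(1)$, with $\kappa$ in a finite set of nonzero constants. By the observation it is not a power of $2$. This proves (b).

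A grid crossing on a new line gives an equation $2^b-\mu2^a=c$. This is impossible if $c$ has four terms. If $c=c_i$, the terms must cancel in pairs. Then either the crossing is the chosen one, or $2^b=-\mu_i\tau_{2i-1}$. The latter is impossible because $\mu_i$ is not a negative rational number. This proves (c).

The intersection of two nonparallel new lines depends linearly on $(c_1,c_2,c_3)$. This linear map is onto the plane, since the figure can be translated. So the point is not on $B'$ for large $\nu$. Each of its coordinates involves at least two of the $\tau_j$, and is therefore not a power of $2$. This proves (d) and the claim.

\smallskip
\emph{Step 4: conclusion.} By the claim, (2) and (3) persist. The only new multiple points are the chosen grid crossings, the vertices of the quadrangles, and points of $\ell_\infty$. All of them lift over $R$; on $\ell_\infty$ this holds because distinct elements of $V$ have distinct reductions.

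Only finitely many grid crossings lie on lines other than grid lines and diagonals, and the non-grid lines have finitely many intersections. Choose $i_0\geq2$ so that the grid lines with $i>i_0$ miss all these affine points. Discard the grid lines with $i>i_0+n$, and call the result $\cA$. Then (5) holds with the tail
\[
y=2^{i_0+1},\ x=2^{i_0+1},\ y=2^{i_0+2},\ \dots,\ x=2^{i_0+n}.
\]
For (4), list the horizontal and vertical lines, then the rest of $\mathcal L$, then the input lines, and then the $\ell_i$ and $\ell_i'$ of each quadrangle.

Finally, take a deformation of $\cA$ over $A$, and normalize it as in Step~1. The directions of its lines give a lifting of the reduction of $V$, which satisfies the relations by Lemma~\ref{quadrangle}. By Step~2 this lifting comes from a unique $s\in S(A)$. Every line outside $\mathcal L$ is determined by its direction and a point where two earlier lines meet. So the deformation is the one induced by $s$, which proves (1).
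\end{proof}

\section{Proof of Theorem~\ref{main}}

We may assume that $S$ is affine and that its irreducible components pass through $0$ and are unibranch there. We pass to smaller \'etale neighborhoods of $0$ without comment. Embed $\cX$ in a projective space over $S$, with hyperplane class $H$ so ample that $H^1(X,\Oo(-H))=0$, and that $K_X+\frac12H$ is ample if $K_X$ is $\QQ$-Cartier.

We begin by fixing some constants. Choose a presentation
\begin{equation}\label{presentation}
\Oo_X(-j_0H)^{\beta}\longrightarrow\Oo_X(-j_1H)^{\alpha}\longrightarrow\Omega_X\longrightarrow0,\qquad 1\le j_1\le j_0 .
\end{equation}
Let $\mathcal Q$ be the quotient of the normalization of $\Oo_X$ by $\Oo_X$. Since $X$ is Cohen--Macaulay, $\mathcal Q$ is a torsion free sheaf of rank one on the double curve. So there is a $c_0\ge1$ such that $H^0(\mathcal Q\otimes L^{-1})=0$ for every line bundle $L$ of degree at least $c_0$ on each component of the double curve. Put $N=2(j_0+c_0)+2$.

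We also fix a finite set $\Theta\subset X$. It contains the singular points that are not normal crossings, and the following further points. For each component of $S$ with smooth general fiber, choose a smooth pointed curve mapping to it, through $0$, over which the general fiber is smooth. Over this curve, with parameter $t$, equation \eqref{nc} becomes $xy=t^au_0(z,t)$ with $u_0(z,0)\not\equiv0$. The exponent $a$ is constant along each component of the double curve. The zeros of $u_0(z,0)$ are the points where $t^{a-1}$ is not in the Jacobian ideal of the threefold. This is an algebraic condition, so there are finitely many of them. We include them in $\Theta$.

\begin{lemma}\label{projections}
For general linear projections $\phi,\psi\colon\cX\to\PP^2$, both are finite on $X$, and $\iota=(\phi,\psi)\colon X\to\PP^2\times\PP^2$ is a closed embedding over the complement of a finite set.
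\end{lemma}

\begin{proof}
Fix a finite $\psi$. Consider the subschemes of length two that it maps to a point and that are supported at smooth or normal crossing points. They form a family of dimension at most two. For pairs of points this follows from finiteness. For tangent directions it holds because the tangent spaces have dimension at most three, and $\psi$ is generically immersive on $X$ and on every curve. For a line, meeting the center of $\phi$ is a condition of codimension two. So a general $\phi$ contracts only finitely many of these subschemes.
\end{proof}

Let $\mathcal W\subset\PP^2\times\PP^2\times S$ be the scheme-theoretic image of $\cX$. It is cut out by forms of some bidegree $(e,e)$. Choose enough general points $P_1,\dots,P_m$ on the components of $X$ so that
\begin{equation}\label{unisolvent}
\text{no nonzero section of $\Oo_X(2eH)$ vanishes at all the $P_j$.}
\end{equation}
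By generality, the points $\phi(P_j)$ are distinct and lie outside $\phi(\Theta)$ and the branch curve of $\phi$, and likewise for $\psi$. Moreover $\psi$ is injective on the set $\Pi=\bigcup_j\phi^{-1}(\phi(P_j))$. Extend $P_j$ to a section of $\cX\to S$ on which $\psi$ is constant, and let $q_j\in\PP^2(\Oo_{S,0})$ be its image under $\phi$.

We apply Proposition~\ref{arrangement} twice, both times with $n=24N$.

First we apply it to $\psi$, with a reduced point as base, with the points $\psi(P_j)$, and with $B$ the branch curve of $\psi$. The set $\Sigma$ consists of the images of $\Theta$, of $\Pi\setminus\{P_1,\dots,P_m\}$, and of the points where the reduced curve $\psi^{-1}(B)$ is singular or is not immersed by $\psi$. We obtain an arrangement $\cA^\psi$ with no nontrivial deformations.

Next we apply it to $\phi$, with base $S$ and the points $q_j$. Now $B$ is the union of the branch curve of $\phi$ and the curve $\phi(\psi^{-1}\cA^\psi)$. The set $\Sigma$ consists of the images of $\Theta$ and of the points where the reduced curve $\phi^{-1}(B)$ is singular or is not immersed by $\phi$, with the $\bar q_j$ left out. We obtain an arrangement $\cA^\phi$ with deformation space $S$.

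Let $D_i\in|H|$ be the pullbacks to $X$ of the lines of both arrangements. By parts (2) and (3) of the proposition, they have the following properties.
\begin{itemize}
\item They avoid $\Theta$. At most one passes through any point of the double curve, and its equation is a local parameter on that curve.
\item At smooth points of $X$ they are smooth and pairwise transverse.
\item The points on at least three of them are the $P_j$ and the preimages of the multiple points of the two arrangements. Two curves of each arrangement pass through $P_j$. At each of the other points the relevant projection is \'etale, and no curve of the other arrangement passes.
\end{itemize}

Let $\sigma\colon\tilde X\to X$ be the blow up of all these points. The strict transforms $\tilde D_i$ and the exceptional curves $E_P$ will be called the \emph{branch divisors}. At most two of them pass through any point. We write $H$ also for its pullbacks. The horizontal and vertical lines of the two planes give four base point free pencils on $\tilde X$, with classes $F_1,F_2$ for $\phi$ and $F_3,F_4$ for $\psi$.

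Let $p$ be a prime and $G=(\ZZ/p)^2$. A \emph{labeling} assigns an element $g(\Gamma)\in G$ to each branch divisor $\Gamma$ in such a way that
\[
\sum_ig(\tilde D_i)=0,\qquad g(E_P)=\sum_{D_i\ni P}g(\tilde D_i).
\]
For $\chi\in\operatorname{Hom}(G,\ZZ/p)$, let $a_\chi(\Gamma)\in[0,1)$ be the fractional part of $\chi(g(\Gamma))/p$. We say that $\Gamma$ is \emph{maximal} for $\chi$ if $a_\chi(\Gamma)=1-1/p$.

\begin{lemma}\label{labels}
For some $p\ge3$ there is a labeling with the following properties.
\begin{enumerate}
\item Any two branch divisors that meet have linearly independent labels.
\item For each $\chi\ne0$, each of the four pencils has $N-2$ reduced fibers made of branch divisors $\Gamma$ with $\frac12\le a_\chi(\Gamma)<1-\frac1p$. No two of these $4(N-2)$ fibers have a common component.
\end{enumerate}
\end{lemma}

\begin{proof}
We first find labels in $\QQ^2$, as linear forms in unknown vectors. Give each of the four diagonals its own unknown.

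Cut each tail into $16N$ blocks of three consecutive lines. The middle lines of successive blocks are alternately vertical and horizontal. Each middle line gives a reduced fiber of one of the pencils. It consists of the strict transform and the exceptional curves over the two affine multiple points of the line. Different blocks give fibers without common components. The three labels on such a fiber can be prescribed freely, and they determine the labels of the two outer lines of the block.

Divide the $8N$ blocks of each pencil into $N$ groups of eight. For each group take new unknowns $v,v',v''$, and give its eight fibers the labels $(\pm v,\pm v',\pm v'')$, with all choices of signs. Call the lines that are neither diagonals nor in a tail \emph{free}. Their labels are further unknowns, subject only to the relation $\sum g(\tilde D_i)=0$.

We claim that the labels of two branch divisors that meet are not proportional as linear forms. Suppose first that neither involves a free line. Modulo the unknowns of the diagonals, the labels in the tails are:
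\begin{itemize}
\item $\pm v$ on a middle line;
\item $\pm v'$ or $\pm v''$ on an exceptional curve inside a block;
\item $\pm v'\pm v$ or $\pm v''\pm v$ on an outer line;
\item a sum of two labels of outer lines from different groups on an exceptional curve between two blocks.
\end{itemize}
These are nonzero. Two of them are proportional only for two exceptional curves or for two parallel lines, and these do not meet on $\tilde X$. This settles the first case.

Otherwise, let $I$ and $J$ be the sets of free lines involved in the two labels. The curves in $I\cup J$ have a common point, so some free line is not among them. Solving the relation for that line, we may treat the labels in $I\cup J$ as independent unknowns. The claim is then clear if $I\ne J$. If $I=J$, the two divisors are a free line and an exceptional curve on it. Their labels differ by the sum of the labels of two diagonals, or of a diagonal and a line of the tail. This is a nonzero form not involving $I$, and the claim follows.

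Choose general values in $\QQ^2$ for the unknowns. Then the determinant of the labels of any two divisors that meet is nonzero. So is
\[
\epsilon_1\det(v_2,v_3)+\epsilon_2\det(v_3,v_1)+\epsilon_3\det(v_1,v_2)
\]
for any three distinct unknowns $v_1,v_2,v_3$ of the groups and any nonzero $\epsilon\in\{0,\pm1\}^3$. Clear denominators, and reduce modulo a prime $p\geq 3$ dividing none of these numbers. Then (1) holds.

A character $\chi\ne0$ takes a value in $\{0,\pm1\}$ on at most two unknowns of the groups, since the displayed expression vanishes for $\epsilon_i=\chi(v_i)$. In each group containing no such unknown, one choice of signs gives a fiber as in (2).
\end{proof}

Fix such a labeling and put
\[
L_\chi=\Big(\sum_ia_\chi(\tilde D_i)\Big)H-\sum_Pm_{\chi,P}E_P,\qquad
m_{\chi,P}=\Big\lfloor\sum_{D_i\ni P}a_\chi(\tilde D_i)\Big\rfloor .
\]
The coefficient of $H$ is an integer. Writing $\tilde D_i=H-\sum_{P\in D_i}E_P$, we have the formal identities
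\[
L_\chi=\sum_\Gamma a_\chi(\Gamma)\Gamma,\qquad
L_\chi+L_{\chi'}-L_{\chi+\chi'}=\sum_\Gamma\lfloor a_\chi(\Gamma)+a_{\chi'}(\Gamma)\rfloor\Gamma .
\]
As in \cite{Pa91}, the equations of the branch divisors make $\bigoplus_\chi\Oo(-L_\chi)$ an algebra, whose spectrum is a $G$-cover $\pi\colon Y\to\tilde X$. By Lemma~\ref{labels}(1), near each of its points $Y$ is obtained by taking $p$-th roots $w_\Gamma$ of the equations of the branch divisors there. The summand $\Oo(-L_\chi)$ is generated by $\prod w_\Gamma^{pa_\chi(\Gamma)}$.

The $D_i$ and the blown up points extend over $S$ with all their incidences. So the same construction gives a flat projective family $\cY\to S$ and a morphism $h\colon\cY\to\cX$ that restricts to $\sigma\pi$.

\begin{lemma}
The family $\cY$ satisfies parts {\rm(2)}, {\rm(3)} and {\rm(4)} of Theorem~\ref{main}.
\end{lemma}

\begin{proof}
The local assertions of (2) follow from the local equations. Every component of $\tilde X$, or of its double curve, meets every $\tilde D_i$. So the stabilizer of a component of its preimage contains all the inertia groups, and these generate $G$. The preimage is therefore irreducible. This proves (2), and shows that $Y$ is a surface.

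Let $\tilde D$ be the sum of the branch divisors and $c=1-1/p\ge2/3$. For every $i$, the class $K_Y$ is the pullback of
\[
K_{\tilde X}+c\tilde D=\sigma^*(K_X+cH)+\sum_PE_P+c(\tilde D-\sigma^*D_i).
\]
The first term is the pullback of an ample class and the rest is effective. So the class is big on every component. It is positive on each nonexceptional curve, because $i$ can be chosen so that the effective part does not contain that curve. If $r\ge3$ curves pass through $P$, its degree on $E_P$ is $-1+c(r-1)>0$. By the Nakai criterion it is ample. This proves (3).

By (2), a singular point of a nearby fiber of $\cX$ gives a singular point of the fiber of $\cY$. Conversely, consider one of the curves used to define $\Theta$. Over it, at the normal crossing points where $h$ is ramified, $\cY$ has the form $xy=t^a\cdot(\text{unit})$. So its fibers for small $t\neq0$ are smooth. This proves (4).
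\end{proof}

It remains to find all deformations of $Y$. The tails were added for the sake of the following vanishing statement.

\begin{lemma}\label{vanishing}
Let $\chi\neq0$. Let $L$ be a line bundle on $\tilde X$ that is numerically equivalent to $\sum\delta_\Gamma\Gamma-bH$, where $0\le b\le j_0$ and $0\le\delta_\Gamma<1$. Assume that $\delta_\Gamma\ge a_\chi(\Gamma)$ whenever $\Gamma$ is not maximal for $\chi$. Then $H^0(L^{-1})=H^1(L^{-1})=0$.
\end{lemma}

\begin{proof}
We first show that $F-H$ is nef, where $F=F_1+\dots+F_4$. The class $F_1+F_2-H$ is represented by an effective divisor over the line at infinity of the first plane, and $F_3+F_4-H$ by one over the line at infinity of the second. These divisors have no common component. So every curve has nonnegative intersection with one of them. Since the $F_i$ are nef, so is $F-H$.

Now subtract one half of each fiber given by Lemma~\ref{labels}(2). We get
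\[
L\equiv\Delta+(j_0+c_0)(F-H)+(j_0+c_0-b)H,
\]
where $\Delta$ is a combination of branch divisors with coefficients in $[0,1)$.

Take a resolution of the normalization of $\tilde X$ that is an isomorphism over its smooth locus. There $\Delta$ has simple normal crossing support, and $L-\Delta$ is nef and big on each component. By Kawamata--Viehweg vanishing \cite[Theorem~2.64]{KM98}, the groups $H^0$ and $H^1$ of $L^{-1}$ vanish on the resolution. By the Leray spectral sequence they vanish on the normalization. Also $L$ has degree at least $c_0$ on each component of the double curve, so $H^0(\mathcal Q\otimes L^{-1})=0$. The normalization sequence now gives the result.
\end{proof}

\begin{lemma}\label{trivial}
$G$ acts trivially on $\Ext^1(\Omega_Y,\Oo_Y)$.
\end{lemma}

\begin{proof}
The local description of $h$ shows that $0\to h^*\Omega_X\to\Omega_Y\to\Omega_{Y/X}\to0$ is exact, and that $\mathcal{E}xt^1(\Omega_{Y/X},\Oo_Y)$ is the sheaf $\mathcal N=h^*T_X/T_Y$. At a ramified normal crossing point both assertions hold because $h$ is the product of $w\mapsto w^p$ and the identity of a nodal curve. Since $\Omega_{Y/X}$ is torsion, we get an exact sequence
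\[
H^0(\mathcal N)\longrightarrow\Ext^1(\Omega_Y,\Oo_Y)\longrightarrow\Ext^1(h^*\Omega_X,\Oo_Y).
\]

By \eqref{presentation}, the last group is an extension of a subspace of $H^1(Y,j_1H)^\alpha$ by a subquotient of $H^0(Y,j_0H)^\beta$. Lemma~\ref{vanishing}, applied to $L_\chi-j_1H$ and $L_\chi-j_0H$, shows that $G$ acts trivially on both spaces. It remains to treat $H^0(\mathcal N)$.

Fix $\chi\ne0$, and let $D_\chi$ be the sum of the branch divisors that are not maximal for $\chi$. From $\partial_w=pw^{p-1}\partial_z$ we see that the $\chi$-summand of $\pi_*\mathcal N$ is
\[
\mathcal N_\chi=\big(\sigma^*T_X/T_{\tilde X}(-\log D_\chi)\big)\otimes\Oo(-L_\chi).
\]
Let $\xi\in H^0(\mathcal N_\chi)$. We trivialize $L_\chi$ locally and represent $\xi$ by sections $v$ of $\sigma^*T_X$. We must show that $\xi=0$.

Write $\sigma^*D_i=Z_i+Z_i'$, where $Z_i'$ is the sum of the maximal divisors in it. Let $f_i$ be a local equation of $D_i$ in $X$. The rule $v\mapsto v(f_i)$ defines a map $\mathcal N_\chi\to\Oo_{Z_i}(H-L_\chi)$. There is an exact sequence
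\[
0\longrightarrow\Oo(Z_i'-L_\chi)\longrightarrow\Oo(H-L_\chi)\longrightarrow\Oo_{Z_i}(H-L_\chi)\longrightarrow0 .
\]
Lemma~\ref{vanishing} applies to $L_\chi-H$, and also to
\[
L_\chi-Z_i'\equiv\Big(\sum_\Gamma a_\chi(\Gamma)\Gamma-Z_i'+\tfrac1p\sigma^*D_i\Big)-\tfrac1pH .
\]
So the sheaf on $Z_i$ has no nonzero sections. Therefore
\begin{equation}\label{tangent}
v(f_i)\ \text{vanishes on $Z_i$ for every $i$.}
\end{equation}

Wherever $v$ is a vector field on $\tilde X$, \eqref{tangent} shows that it is tangent to every nonmaximal $\tilde D_i$. Thus $\xi=0$ away from the exceptional curves. Let $E=E_P$ be one of these.

Suppose that $E$ is not maximal. Two of the $f_i$ are local coordinates at $P$, so \eqref{tangent} gives $v\in\sigma^*T_X(-E)=T_{\tilde X}(-\log E)$. Hence $\xi=0$ near $E$.

Suppose that $E$ is maximal. Consider the image of $\xi$ in
\[
(\sigma^*T_X/T_{\tilde X})\otimes\Oo(-L_\chi)|_E\cong\Oo_E(1-m_{\chi,P}).
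\]
At the point $E\cap\tilde D_i$ the image of $d\sigma$ is the kernel of $df_i$. So by \eqref{tangent} this section vanishes where $E$ meets a nonmaximal $\tilde D_i$. Let $r'$ be the number of these points. At least three curves pass through $P$, and $p\ge3$. Therefore $m_{\chi,P}\ge1$ if $r'=1$, and $m_{\chi,P}\ge2$ if $r'=0$. In all cases $r'>1-m_{\chi,P}$, and the section is zero. So $v$ is a vector field on $\tilde X$, and again $\xi=0$ near $E$.
\end{proof}

We can now prove part (1) of Theorem~\ref{main}. Let $Y_A$ be a deformation of $Y$. By Lemmas~\ref{trivial} and~\ref{equivariant}, it gives a deformation $\tilde X_A$ of $\tilde X$ with liftings $\tilde D_{i,A}$ and $E_{P,A}$ of the branch divisors. These data are well defined up to isomorphism, and they determine $Y_A$.

Since $R^1\sigma_*\Oo_{\tilde X}=0$, the sheaf $\sigma_*\Oo_{\tilde X_A}$ defines a deformation $X_A$ of $X$. The curve $E_{P,A}\cong\PP^1_A$ maps to a section $P_A$ of $X_A$. By Nakayama's lemma the ideal of this section generates the ideal of $E_{P,A}$. So $\tilde X_A$ maps to the blow up of these sections, and this map is an isomorphism because it is one on the closed fiber.

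The divisor $\tilde D_{i,A}+\sum_{P\in D_i}E_{P,A}$ is principal near each exceptional curve, again because $R^1\sigma_*\Oo_{\tilde X}=0$. It therefore descends to a Cartier divisor $D_{i,A}\subset X_A$ that lifts $D_i$ and contains $P_A$ for each blown up point $P\in D_i$.

\textit{Claim:} The maps $\phi$ and $\psi$ lift to $X_A$, in such a way that every $D_{i,A}$ is the pullback of a line.

Let $D_1,D_2,D_3$ come from three concurrent lines of one arrangement. By transversality, $D_{1,A}$ and $D_{2,A}$ cut out the same divisor on $D_{3,A}$, namely the union of the sections over the common point. So $\Oo(D_{1,A}-D_{2,A})$ is trivial on $D_{3,A}$ and on $X$.

Since $H^1(X,\Oo(-H))=0$, we have $H^0(\Oo_{D_3})=\CC$, and $H^1(\Oo_X)\to H^1(\Oo_{D_3})$ is injective. By induction on the length of $A$, it follows that $\Oo(D_{1,A}-D_{2,A})$ is trivial on $X_A$. By symmetry, the three divisors are defined by sections $s_1,s_2,s_3$ of one line bundle. On $D_{3,A}$ we have $s_1=cs_2$ for a unit $c\in A$. Hence $s_1-cs_2=c's_3$ for some $c'\in A$, which is a unit because $D_1\ne D_2$.

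Now use Proposition~\ref{arrangement}(4). The lines $x=2$ and $y=2$ show that the divisors over $\ell_\infty$, $x=1$ and $y=1$ are linearly equivalent on $X_A$. Their equations define a lift of the projection. Going through the lines in order, we see that the equation of every other divisor of the arrangement is an $A$-linear combination of these three. This proves the claim.

Call the lifts $\phi_A$ and $\psi_A$. Because of the sections $P_A$, the lines just obtained form deformations of $\cA^\phi$ and $\cA^\psi$. Apply Proposition~\ref{arrangement}(1) and change coordinates. Then the second deformation is constant, and the first is induced by a unique $s\in S(A)$.

The point $s$ depends only on the isomorphism class of $Y_A$. If $Y_A$ is the pullback of $\cY$ by a point of $S(A)$, then $s$ is that point. Hence $S(A)\to\Def(Y)(A)$ is injective.

For surjectivity, let $X_s$ and $Y_s$ be the pullbacks of $\cX$ and $\cY$ by $s$, and put $\iota_A=(\phi_A,\psi_A)$. The section $P_{j,A}$ lies on two divisors of each arrangement. Therefore
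\[
\iota_A(P_{j,A})=(q_j(s),\psi(P_j)),
\]
and this point lies on the pullback $\mathcal W_s$ of $\mathcal W$ by the definition of $q_j$.

Take an equation of $\mathcal W_s$ of bidegree $(e,e)$ and pull it back by $\iota_A$. The resulting section vanishes along every $P_{j,A}$. Suppose that it is zero modulo an ideal $I\subset A$ killed by the maximal ideal. Then it lies in $H^0(X,2eH)\otimes I$, and it is zero by \eqref{unisolvent}. By induction on the length of $A$, the map $\iota_A$ factors through $\mathcal W_s$.

By Lemma~\ref{projections} and Nakayama's lemma, $\cX\to\mathcal W$ is an isomorphism near all but finitely many points of the central fiber. The same then holds for $X_s\to\mathcal W_s$. So outside a finite set we obtain a morphism $X_A\to X_s$ that lifts the identity and commutes with both projections. It is an isomorphism there by flatness. Since $X$ is Cohen--Macaulay, functions on $X_A$ and $X_s$ extend uniquely across finite sets. The isomorphism therefore extends to all of $X_A$.

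This isomorphism commutes with the projections. Hence it identifies the divisors $D_{i,A}$, the sections $P_A$ in which they meet, and the blow up $\tilde X_A$ with the corresponding objects for $X_s$. By Lemma~\ref{equivariant}, $Y_A\cong Y_s$. This completes the proof of Theorem~\ref{main}.\qed

\end{document}
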